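\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,mathrsfs,mathtools,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\kk{\mathbf{k}}
\newcommand\Ccal{\mathcal{C}}
\newcommand\Xcal{\mathcal{X}}
\newcommand\Fscr{\mathscr{F}}
\newcommand\Gscr{\mathscr{G}}
\newcommand\Oscr{\mathscr{O}}
\newcommand\mgot{\mathfrak{m}}
\newcommand\ol{\overline}
\newcommand\Mbar{\overline{\mathcal M}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}

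\begin{document}

\title[A finite cover of $M_g$ is a union of $g-1$ affine varieties]
{A finite cover of the moduli space $M_g$ is a union of $g-1$ affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Looijenga conjectured that the moduli space $M_g$ of smooth curves of genus
$g\ge2$ is a union of $g-1$ affine open subsets. We prove that this holds
after passing to a finite branched cover, in every genus and over every
algebraically closed field. For $n\ge1$, the moduli space $M_{g,n}$ has a
finite cover which is a union of $g$ affine open subsets. Both numbers are
optimal over $\C$. We deduce vanishing theorems for coherent and
constructible sheaves, and we obtain a corresponding covering theorem, with
Stein open sets, for every quotient of Teichm\"uller space by a group of
pure mapping classes.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

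The Teichm\"uller space $T(g,n)$ of Riemann surfaces of genus $g$ with $n$
punctures is Stein, by a theorem of Bers and Ehrenpreis \cite{BE}.
Forstneri\v c \cite{Forstneric} recently proved the same for the universal
family $V(g,n)$, $n\ge1$, and embedded it properly in a Euclidean space by
fibrewise algebraic functions. The manifold $V(g,n)$ is the quotient of
$T(g,n+1)$ by the group of mapping classes which push the last puncture
around the surface. Larger groups destroy Steinness. The quotient of
$T(g,n)$ by the whole pure mapping class group is the moduli space
$M_{g,n}$, and $M_g=M_{g,0}$ contains compact curves when $g\ge3$. The basic
question is then how many Stein, or affine, open sets are needed to cover it.

Looijenga conjectured that $g-1$ affine open sets suffice for $M_g$
(see Hain and Looijenga \cite{HL} and Roth and Vakil \cite{RV}). This would
give a common explanation of the theorem of Diaz \cite{Diaz}, that complete
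subvarieties of $M_g$ have dimension at most $g-2$, and of Harer's bound
$4g-5$ on the virtual cohomological dimension of the mapping class group
\cite{Harer}. For $g\le5$, the conjecture was proved by Fontanari and
Pascolutti \cite{FPa}, after Fontanari and Looijenga \cite{FL} had found
affine stratifications. (A general proof was announced in the preprint
arXiv:math/9804078, but the later literature \cite{RV,Mondello,BBP} records
the problem as open.) The flag of Weierstrass loci introduced by Arbarello
\cite{Arbarello} has the expected length, but most of its strata are not
affine \cite{AM}. In arbitrary genus, Mondello \cite{Mondello} bounded the
Dolbeault cohomological dimension of $M_g$ by $2g-2$, while the conjecture
predicts $g-2$.

We work over an algebraically closed field $\kk$. Varieties are reduced and
irreducible, and a \emph{finite cover} is a finite surjective morphism from
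a normal variety. For $g\ge2$ set
\[
	d(g,0)=g-2,\qquad d(g,n)=g-1\ \ \text{if}\ n\ge1.
\]
Our main result is that Looijenga's conjecture holds up to a finite cover.

\begin{theorem}\label{th:main}
For every $g\ge2$ and $n\ge0$ there is a finite cover $W\to M_{g,n}$ such
that $W$ is a union of $d(g,n)+1$ affine open subsets.
\end{theorem}

The cover is in general branched, and we do not prove the conjecture for
$M_g$ itself; see Problem \ref{prob:descent}. Over $\C$, the number of open
sets cannot be reduced on any finite cover. Indeed, the coherent
cohomological dimension of $M_{g,n}$ is at least $d(g,n)$ by Fullarton and
Putman \cite{FPu} and Brendle, Broaddus and Putman \cite{BBP}, and this
invariant is preserved by finite surjective morphisms
\cite[Proposition 1.1]{Hartshorne}.

Theorem \ref{th:main} is deduced in Sect.\ \ref{sec:proof} from the more
precise Theorem \ref{th:cover}. The variety $W$ parametrises curves with
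points satisfying a linear equivalence
\begin{equation}\label{eq:relation}
	\sum_{j=1}^N n_j(q_j-p)\ \sim\ \sum_{i=1}^s m_i(x_i-p),
	\qquad s=d(g,n).
\end{equation}
Counting how many of the points $x_i$ coincide with $p$ gives a flag of
length $s$ in $W$, each member of which is cut out in the preceding one by a
section of a line bundle. We make these line bundles ample on a
compactification of $W$ by adding a large effective divisor at infinity.
Powers of the sections then extend, and their nonvanishing loci form the
required cover. Two choices make this possible. The points $q_2,\ldots,q_N$
lie on a divisor passing through all nodes of all stable curves, so they
detect every degeneration, and the weights $n_j$ decrease very rapidly. The
tools are prepared in Sect.\ \ref{sec:infinity}, and the divisor at infinity
is constructed in Sect.\ \ref{sec:cover}. In Sect.\ \ref{sec:abel} we find
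weights for which $W$ is finite over the moduli space.

Flags defined by collisions among the zeros and poles of a function go back
to Arbarello \cite{Arbarello}, Diaz \cite{Diaz} and Looijenga
\cite{Looijenga1995}. The count $g-2$, obtained from $g$ conditions on two
moving points, also occurs in the work of Grushevsky and Krichever
\cite{GK}. Our estimates use N\'eron's local pairing, its description by
electrical networks (see Zhang \cite{Zhang}), and Tate's limit argument in
families (see Silverman \cite{Silverman} and Yuan and Zhang \cite{YZ}). The
use of the positivity of this pairing to control collisions of points is in
the spirit of Mumford \cite{Mumford}.

We now record the vanishing theorems which follow formally from
Theorem \ref{th:main}. They are the ones predicted by the conjecture; see
\cite{RV,Mondello}. Over $\C$, the bound in part (b) appears in the preprint
\cite{Looijenga2012}, which we do not use.

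\begin{corollary}\label{cor:vanishing}
Let $g\ge2$ and $n\ge0$. The following hold in every characteristic.
\begin{enumerate}[\rm (a)]
\item If $\Fscr$ is a quasi-coherent sheaf on $M_{g,n}$, then
$H^i(M_{g,n},\Fscr)=0$ for $i>d(g,n)$.
\item If $\Fscr$ is a constructible torsion sheaf in the \'etale topology,
then $H^i(M_{g,n},\Fscr)=0$ for $i>d(g,n)+\dim\supp\Fscr$.
\end{enumer ate}
\end{corollary}

\begin{proof}
Let $\pi:W\to M_{g,n}$ be as in Theorem \ref{th:main}. Both statements hold
on $W$, by the Mayer--Vietoris spectral sequence and the vanishing theorems
of Serre and Artin on affine varieties. Part (a) descends by
\cite[Proposition 1.1]{Hartshorne}.

For (b), let $V$ be the closure of $\supp\Fscr$. We use induction on
$\dim V$ and descending induction on $i$, the claim being clear for
$i>2\dim V$. Choose a dense open subset $\iota:V^\circ\to V$ over which the
reduced preimage of $V$ is a finite \'etale cover, up to a universal
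homeomorphism. For $\Gscr=\iota_!\iota^*\Fscr$, summation over the sheets
is a surjection $\pi_*\pi^*\Gscr\to\Gscr$. Its source has $H^i=0$, and its
kernel has $H^{i+1}=0$ by induction. Hence $H^i(\Gscr)=0$. The support of
$\Fscr/\Gscr$ has smaller dimension, so $H^i(\Fscr)=0$.
\end{proof}

Over $\C$, the same proof works in the classical topology. Applied to local
systems on $M_g$, part (b) gives Harer's number $4g-5$. Applied to the
constant sheaf on a complete subvariety, it gives the theorem of Diaz.

The next corollary applies to every quotient lying between Teichm\"uller
space and moduli space, for example to the Torelli space.

\begin{corollary}\label{cor:Teich}
Let $g\ge2$, $n\ge0$, and let $\Gamma$ be any subgroup of the pure mapping
class group. Then $T(g,n)/\Gamma$ has a finite branched cover which is a
union of $d(g,n)+1$ Stein open sets. Moreover,
$H^i(T(g,n)/\Gamma,\Fscr)=0$ for every coherent analytic sheaf $\Fscr$ and
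every $i>d(g,n)$.
\end{corollary}

\begin{proof}
Let $\Gamma_3$ be the level $3$ subgroup, which acts freely on $T(g,n)$.
The cover $W$ constructed below factors through $T(g,n)/\Gamma_3$. Its
pullback $W'$ to $T(g,n)/(\Gamma\cap\Gamma_3)$ is an unramified covering of
$W$, and the map $\pi:W'\to T(g,n)/\Gamma$ is finite. Unramified coverings
of Stein spaces are Stein \cite{Stein}, which proves the first claim. Since
$T(g,n)/\Gamma$ is normal, the trace makes $\Fscr$ a direct summand of
$\pi_*\pi^*\Fscr$. The second claim follows from Cartan's Theorem B.
\end{proof}

A positive answer to the following question would turn
Theorem \ref{th:main} into a proof of the full conjecture.

\begin{problem}\label{prob:descent}
Suppose that a normal quasi-projective variety has a finite cover which is
a union of $k$ affine open sets. Is the variety itself such a union?
\end{problem}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

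Let $S$ be a component of the moduli scheme of smooth curves of genus $g$
with level structure, the level being at least $3$ and invertible in $\kk$.
Let $\Ccal\to S$ be the universal curve. Then $S\to M_g$ and
$\Ccal\to M_{g,1}$ are finite covers. The family extends to a stable curve
$\ol\Ccal\to\ol S$ over the normalisation $\ol S$ of $\ol M_g$ in $S$
\cite[2.24]{deJong}. We write $\Ccal^k$ for the $k$-fold fibre power over
$S$, and $\Ccal_X=X\times_S\Ccal$. Let $\Sigma\subset\ol\Ccal$ be the scheme
of nodes. Where the family has the local equation $zw=\tau$, the ideal of
$\Sigma$ is $(z,w)$.

\begin{lemma}\label{lem:Q}
There is an effective Cartier divisor $Q\subset\ol\Ccal$ which contains
$\Sigma$, is finite and flat over $\ol S$, and has at least two distinct
points in every fibre.
\end{lemma}

\begin{proof}
Choose a very ample line bundle $G$ such that $\mathscr I_\Sigma\otimes G$
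is globally generated, and set $B=H^0(\mathscr I_\Sigma\otimes G^{h+1})$.
The restriction of $B$ to any component of any fibre has dimension at least
$h+1$. On a given fibre, the sections of $G^{h+1}$ which vanish at only one
point form a set of dimension at most $3$. Indeed, once the point is chosen,
there are finitely many possible orders of vanishing on its branches, and
these determine the section up to at most two scalars. Hence, the elements
of $B$ which vanish on a component of this fibre, or at only one of its
points, have codimension at least $h-2$. If $h-2>\dim\ol S$, the zero
divisor of a general element of $B$ has the stated properties.
\end{proof}

We fix $Q$ and denote its degree by $N-1$. Let $Z$ be the normalisation of
$S$ in a finite field extension over which the generic fibre of $Q$ splits.
Then $Q$ pulls back to a sum $q_2+\cdots+q_N$ of sections of $\Ccal_Z$. Set
$Y=\Ccal_Z$, and let $p$ be the tautological section of $\Ccal_Y$. Sections
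keep their names after base change.

\begin{theorem}\label{th:cover}
Given $s\ge0$ and positive integers $m_1,\ldots,m_s$, there is a positive
integer $n_*$ with the following property. Let $n_1,\ldots,n_N$ be integers
such that
\begin{equation}\label{eq:weights}
	n_N\ge n_*,\qquad n_j\ge(n_{j+1}+\cdots+n_N)^2\quad(1\le j<N).
\end{equation}
Let $W$ be a normal variety with a finite morphism to $Y$, not necessarily
surjective. Assume that $q_1,x_1,\ldots,x_s$ are sections of $\Ccal_W$ such
that \eqref{eq:relation} holds on every fibre. Then $W$ is a union of $s+1$
affine open subsets.
\end{theorem}

To produce such varieties we use weighted Abel maps. We call
$c=(c_1,\ldots,c_g)\in\Z^g$ \emph{good} if
\[
	\mu_c:C^g\to\Pic^{c_1+\cdots+c_g}(C),\qquad
	\mu_c(y_1,\ldots,y_g)=\sum_i c_iy_i,
\]
is finite for every smooth projective curve $C$ of genus $g$ over $\kk$.
The map is then also surjective, for dimension reasons.

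\begin{proposition}\label{prop:good}
The set of good vectors contains a coset of $b\Z^g$ for some integer $b\ge1$.
\end{proposition}

These two results are proved in Sects.\ \ref{sec:cover} and \ref{sec:abel}.

\begin{proof}[Proof of Theorem \ref{th:main}]
Assume first that $n=0$, and take $s=g-2$. In \eqref{eq:relation}, the $g$
points $p,q_1,x_1,\ldots,x_{g-2}$ have the weights
\[
	\Big(\sum_i m_i-\sum_j n_j,\ n_1,\ -m_1,\ldots,-m_{g-2}\Big).
\]
By Proposition \ref{prop:good}, this vector is good if the numbers $m_i$,
$n_1$ and $n_2+\cdots+n_N$ lie in suitable classes modulo $b$. We first
choose $m_i>0$ in these classes. We then choose $n_N,n_{N-1},\ldots,n_1$,
in this order, satisfying both the congruences and \eqref{eq:weights}. The
closed subset of $Z\times_S\Ccal^g$ defined by \eqref{eq:relation} is proper
over $Z$, with finite nonempty fibres. Let $W$ be the normalisation of a
component which dominates $Z$. It is finite over $Z$, hence also over $Y$,
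and Theorem \ref{th:cover} applies.

For $n=1$, take $s=g-1$ and make $(n_1,-m_1,\ldots,-m_{g-1})$ good in the
same way. Now \eqref{eq:relation} defines a closed subset of
$Y\times_S\Ccal^g$ which is finite and surjective over $Y$. We obtain a
finite cover $W\to\Ccal$ which is a union of $g$ affine open sets.

For $n\ge2$, let $S_n\subset\Ccal^n$ be the locus of distinct points, a
finite cover of $M_{g,n}$. The first projection $S_n\to\Ccal$ is an affine
morphism, since it is a composition of families of punctured curves. Hence
$W\times_\Ccal S_n$ is also a union of $g$ affine open sets.
\end{proof}

\section{Line bundles and divisors at infinity}\label{sec:infinity}

In this section, $X$ is a normal variety with a proper morphism to $S$. A
\emph{model} of $X$ is a normal projective compactification $\ol X$ to which
this morphism extends as a morphism to $\ol S$. Any two models are dominated
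by a third. We identify line bundles and Cartier divisors with their
pullbacks to dominating models, and we pass to such models whenever needed.
Line bundles are written additively, with rational coefficients. We write
$G\succeq G'$ if $G-G'$ is nef. For divisors, $u\ge u'$ means that $u-u'$
is effective.

A \emph{boundary divisor} is a $\Q$-Cartier divisor on a model, supported on
$\ol X\setminus X$. Let $\delta$ be the pullback of the divisor of singular
curves on the moduli stack $\Mbar_g$. It is an effective Cartier divisor with
support $\ol X\setminus X$, so every boundary divisor lies between two
multiples of $\delta$.

Set $K=\kk((t))$ and $R=\kk[[t]]$. An \emph{arc} is a morphism
$\xi:\Spec K\to X$. It extends to a morphism $\Spec R\to\ol X$, and the image
of the closed point is its \emph{centre}. Every closed point of $\ol X$ is
the centre of an arc. For a boundary divisor $u$, let $u(\xi)\in\Q$ be the
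order of its pullback to $\Spec R$. Then $u\ge0$ if and only if
$u(\xi)\ge0$ for all arcs.

Finitely many boundary divisors $u_j$ have a \emph{maximum} $u$. This is a
boundary divisor such that the divisors $u-u_j$ are effective and their
supports have no common point. To obtain it, clear denominators and take the
normalised blow-up of the fractional ideal $\sum_j\Oscr(u_j)$. Clearly,
$u(\xi)=\max_ju_j(\xi)$.

A section $a$ of $\Ccal_X$ defines a morphism from a model to $\Mbar_{g,1}$.
Let $\omega_a$ be the pullback of the cotangent line bundle $\psi$. We use
the following theorem of Keel \cite[Theorem 0.4]{Keel}: \emph{$\psi$ is nef,
and it is big on every subvariety of positive dimension which is not
contained in the boundary.}

Two sections $a,b$ define a morphism from a model to $\Mbar_{g,2}$. The
latter is the universal curve over $\Mbar_{g,1}$, and its canonical section
$\Delta$, the locus where the two points collide, has normal bundle $-\psi$.
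Let $\Delta_{ab}=\Delta_{ba}$ be the pullback of $\Oscr(\Delta)$. In
particular, $\Delta_{aa}=-\omega_a$. We have
\begin{equation}\label{eq:nef}
	\omega_a\succeq0,\qquad \omega_a+\Delta_{ab}\succeq0.
\end{equation}
Indeed, on $\Mbar_{g,2}$ the second bundle is trivial along $\Delta$, and it
has nonnegative degree on every curve not contained in $\Delta$.

\begin{lemma}\label{lem:ample}
Assume that the morphism $X\to\Ccal$ defined by a section $p$ is finite.
Then every model is dominated by one which carries a boundary divisor $e$
such that $\omega_p-\epsilon e$ is ample for all rational
$\epsilon\in(0,1]$.
\end{lemma}

\begin{proof}
Let $A$ be ample on a model on which $\omega_p$ is defined. We apply
Nakamaye's theorem, in the form proved by Birkar \cite{Birkar} in every
characteristic. It says that for small $\eta>0$, the stable base locus of
$\omega_p-\eta A$ is the union of the subvarieties of positive dimension on
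which the nef bundle $\omega_p$ is not big. By Keel's theorem, this locus is
disjoint from $X$. On the normalised blow-up of the base ideal of a suitable
multiple, there is a boundary divisor $e_0$ such that
$\omega_p-\eta A-e_0$ is nef and $-e_0$ is relatively ample. For small
$\eta'>0$, the bundle $\eta A-\eta'e_0$ is ample. Take $e=(1+\eta')e_0$.
Then $\omega_p-e$ is ample, and the claim follows since $\omega_p$ is nef.
\end{proof}

An arc $\xi$ gives a curve over $K$, whose minimal regular model
$\Xcal\to\Spec R$ is semistable. The dual graph of its special fibre has
$\delta(\xi)$ edges. We give every edge resistance $1$. Each section
specialises to a unique component, that is, to a vertex. Let $r_\xi(a,b)$ be
the effective resistance between the vertices of $a$ and $b$. Effective
resistance is a metric on the set of vertices, and
$r_\xi(a,b)\le\delta(\xi)$.

For formal combinations of sections $D=\sum d_aa$ and $D'=\sum d'_bb$, with
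integer coefficients and of degree zero, define the symmetric bilinear
expressions
\[
	L(D,D')=-\sum_{a,b}d_ad'_b\,\Delta_{ab},\qquad
	r_\xi(D,D')=-\frac12\sum_{a,b}d_ad'_b\,r_\xi(a,b).
\]
From the definitions and the triangle inequality,
\begin{gather}
	L(a-p,b-p)=\omega_p+\Delta_{pa}+\Delta_{pb}-\Delta_{ab},
	\label{eq:L}\\
	0\le r_\xi(a-p,b-p)\le r_\xi(a-p,a-p)=r_\xi(p,a)\le\delta(\xi).
	\label{eq:r}
\end{gather}

The next proposition contains what we need about the N\'eron pairing. It is
essentially known (cf.\ \cite{Silverman,Zhang,YZ}). We include a proof
because the uniformity in $D$ is important.

\begin{proposition}\label{prop:Neron}
There are a constant $C_S$ and an ample line bundle $A_S$ on $\ol S$ such
that the following hold for all $X$, $D$ and $D'$ as above.
\begin{enumerate}[\rm (a)]
\item If $D'\sim0$ on every fibre of $\Ccal_X$, then $L(D,D')$ is the class
of a boundary divisor $V$ with $V(\xi)=r_\xi(D,D')$ for every arc $\xi$.
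\item There is a boundary divisor $v\preceq L(D,D)+A_S$ such that
\[
	|v(\xi)-r_\xi(D,D)|\le C_S\,\delta(\xi)\quad\text{for every arc }\xi.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\langle\cdot,\cdot\rangle$ be Deligne's pairing of line bundles on a
family of nodal curves \cite[Chap.\ XIII, \S5]{ACG}. It is bilinear, it
commutes with base change, and $\langle\Oscr(a),G\rangle=a^*G$ for a section
$a$ of the smooth locus. Hence
$L(D,D')|_X=-\langle\Oscr(D),\Oscr(D')\rangle$. For an arc $\xi$, we have in
the same way $\xi^*L(D,D')=-\langle\Oscr(\ol D),\Oscr(\ol D{}')\rangle$ on
$\Spec R$, where the closures are taken in $\Xcal$.

Line bundles $G,G'$ of degree zero on the generic fibre of $\Xcal$ extend to
$\Q$-line bundles $\ol G,\ol G{}'$ of degree zero on every component of the
special fibre. These extensions are unique up to multiples of the fibre.
Hence the extension $-\langle\ol G,\ol G{}'\rangle$ of
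$-\langle G,G'\rangle$ to $\Spec R$ is canonical and bilinear. We call it the
\emph{N\'eron extension}.

The intersection matrix of the components $\Xcal_\alpha$ of the special
fibre is minus the Laplacian of the dual graph. For $G=\Oscr(D)$ we may
therefore take $\ol G=\Oscr(\ol D+\sum_\alpha\phi(\alpha)\Xcal_\alpha)$,
where $\phi$ is the potential of the current with sources $D$. The correction
term has intersection number $\sum_bd'_b\phi(b)=r_\xi(D,D')$ with
$\ol D{}'$. Thus, the N\'eron extension equals
\begin{equation}\label{eq:Neron}
	\xi^*L(D,D')-r_\xi(D,D')\,[t=0].
\end{equation}

In case (a), $\Oscr(D')$ is pulled back from $X$. Since $\deg D=0$, this
gives a trivialising section of $L(D,D')|_X$ which generates the N\'eron
extension along every arc. By \eqref{eq:Neron}, its divisor $V$ on a model
has the required property.

For (b), let $J\to S$ be the Jacobian, and let $\Theta$ be the line bundle on
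$J$ with fibre $-\langle G,G\rangle$ at $[G]$. It induces twice the principal
polarisation (see \cite{MB}), so it is relatively ample. Choose an ample
$A_S$ on $\ol S$ such that a multiple of $\Theta+A_S$ is very ample on $J$.
Then $\Theta$ has an extension $\ol\Theta$ to a model of $J$ with
$\ol\Theta+A_S\succeq0$. For an arc $y$ of $J$, write $y^*\ol\Theta$ as the
N\'eron extension plus $\lambda(y)[t=0]$. We claim that
\begin{equation}\label{eq:Tate}
	|\lambda(y)|\le C_S\,\delta(y)
\end{equation}
for a constant $C_S$. The canonical isomorphism $[k]^*\Theta\cong k^2\Theta$
respects N\'eron extensions, and it identifies
$[k]^*\ol\Theta-k^2\ol\Theta$ with a boundary divisor. Hence there are
constants $\beta_k$, independent of $y$, with
\begin{equation}\label{eq:quadratic}
	|\lambda(ky)-k^2\lambda(y)|\le\beta_k\,\delta(y).
\end{equation}
Fix the underlying arc of $S$. The scheme $\Pic^0_{\Xcal/R}$ is of finite
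type over $R$, and its $R$-points have finite index in $J(K)$
\cite[Chap.\ 9]{BLR}. On these points, the N\'eron extension comes from a
line bundle on $\Pic^0_{\Xcal/R}$, namely minus the pairing of a Poincar\'e
bundle with itself. Two extensions of a line bundle to $R$-schemes of finite
type differ by a bounded amount on their common $R$-points. So $\lambda$ is
bounded on this subgroup, and hence on $J(K)$ by \eqref{eq:quadratic}. Taking
$k=2$ gives $4\sup|\lambda|\le\sup|\lambda|+\beta_2\delta(y)$ on $J(K)$.
This proves \eqref{eq:Tate} with $C_S=\beta_2/3$.

The morphism $X\to J$ given by $D$ extends to models. The pullback of
$\ol\Theta$ has the form $L(D,D)-v$ for a boundary divisor $v$. It satisfies
(b) by \eqref{eq:Neron} and \eqref{eq:Tate}.
\end{proof}

The following lemma is the reason for passing $Q$ through the nodes.

\begin{lemma}\label{lem:detect}
Set $\gamma=1/(24gN)$. For every arc $\xi$ of $Y$,
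\[
	\max_{2\le j\le N}r_\xi(p,q_j)\ge\gamma\,\delta(\xi).
\]
\end{lemma}

\begin{proof}
Assume that $\delta(\xi)>0$. The stable limit has at most $3g-3$ nodes, so
one of them, $\nu$, has local equation $zw=t^l$ with $l\ge\delta(\xi)/3g$.
It corresponds to a chain of $l$ edges in the dual graph of $\Xcal$. Near
$\nu$, the divisor $Q$ is defined by a series
\[
	a_0+\sum_{i\ge1}(a_iz^i+b_iw^i),\qquad a_i,b_i\in R,
\]
where $\ord a_0\ge l$ since $\Sigma\subset Q$. Consider the concave piecewise
linear function
\[
	f(h)=\min_{i\ge1}\big\{\ord a_0,\ \ord a_i+ih,\ \ord b_i+i(l-h)\big\},
	\qquad 0\le h\le l.
\]
We have $f(l/2)\ge l/2$. Also $f(0)=f(l)=0$, since $Q$ contains neither
branch at $\nu$. By the theory of Newton polygons, the drop in the slope of
$f$ at $h\in(0,l)$ is the number of indices $j$ such that $q_j$ specialises
to $\nu$ and $\ord z(q_j)=h$. Hence all slopes have absolute value at most
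$N$, and $f$ attains its maximum at a point $h=\ord z(q_j)$ with
$\min\{h,l-h\}\ge l/2N$.

This $q_j$ specialises to the $h$-th vertex of the chain. By
Lemma \ref{lem:Q}, some $q_i$ does not specialise to $\nu$. Identifying all
vertices outside the interior of the chain can only decrease resistance, so
\[
	r_\xi(q_i,q_j)\ge h(l-h)/l\ge l/4N.
\]
The lemma now follows from the triangle inequality.
\end{proof}

\section{Proof of Theorem \ref{th:cover}}\label{sec:cover}

We use the notation
\begin{gather*}
	D_j=q_j-p,\qquad F_j=\sum_{i\ge j}n_iD_i,\qquad
	E=\sum_{i=1}^sm_i(x_i-p),\\
	m=1+\sum_{i=1}^sm_i,\qquad
	\Xi=\sum_{i=1}^s(\omega_p+\Delta_{px_i}),\qquad M=10^{-N}n_N,
\end{gather*}
with $F_{N+1}=0$. The hypothesis says that $F_1\sim E$. The bundle $\Xi$ is
nef by \eqref{eq:nef}.

\smallskip
\noindent\emph{Step 1: the flag and the constants.}
Consider $\Ccal^{s+1}$ with the sections $p,x_1,\ldots,x_s$. Let $T_k$ be the
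reduced closed subscheme where at least $k$ of the $x_i$ equal $p$. Thus
$T_0=\Ccal^{s+1}$ and $T_{s+1}=\varnothing$. Over $T_k$, the relative divisor
$\sum_ix_i-kp$ is effective. Pulling back its canonical section by $p$ gives
a section $\sigma_k$ on $T_k$ of the line bundle
\[
	H_k=\sum_i\Delta_{px_i}+k\omega_p=\Xi-(s-k)\omega_p,\qquad 0\le k\le s.
\]
The zero set of $\sigma_k$ is $T_{k+1}$. Fix a model of $\Ccal^{s+1}$ on
which these bundles are defined. Choose an integer $C_1$ such that each
$\sigma_k$ extends to a section of $H_k+C_1\delta$ on the closure $\ol T_k$.

The sections $p,q_2,\ldots,q_N$ are defined over $Y$, and $Y\to\Ccal$ is
finite. By Lemma \ref{lem:ample}, there are an integer $\kappa$ and a
boundary divisor $e_Y$ on a model of $Y$ such that $A=\kappa\omega_p-e_Y$ is
ample and
\begin{equation}\label{eq:A}
	A\succeq A_S,\qquad A\succeq L(D_i,D_j)\quad(2\le i,j\le N).
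\end{equation}
Choose $C_2$ with $e_Y\le C_2\delta$. None of these data depend on the
weights $n_j$ or on $W$. We take $n_*$ so large that $n_N\ge n_*$ implies
\begin{equation}\label{eq:large}
\begin{gathered}
	n_N\ge\max\{4m,C_S\},\qquad M\ge4(ms+\kappa+1),\\
	\gamma M\ge\max\big\{18m,\ 3(mC_1+C_2+1)\big\}.
\end{gathered}
\end{equation}
From now on we work on a model $\ol W$ which maps to the two models just
chosen. The pullback of $A$ is nef.

\smallskip
\noindent\emph{Step 2: a boundary divisor for each point $q_j$.}
Let $V_j$ be given by Proposition \ref{prop:Neron}\,(a) for the pair
$(D_j,F_1-E)$, and let $v_j$ be given by part (b) for $F_j$. Set
\[
	U_j=V_j-\frac{1}{2n_j}v_j,\qquad j=1,\ldots,N.
\]
Every symmetric bilinear form $B$ satisfies
\begin{multline}\label{eq:identity}
	B(D_j,F_1)-\frac{1}{2n_j}B(F_j,F_j)\\
	=\sum_{i<j}n_iB(D_i,D_j)+\frac{n_j}{2}B(D_j,D_j)
	-\frac{1}{2n_j}B(F_{j+1},F_{j+1}).
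\end{multline}
We apply this to $L$ and to $r_\xi$. The last term is small, since
\eqref{eq:weights}, \eqref{eq:r} and \eqref{eq:A} give
\[
	L(F_{j+1},F_{j+1})\preceq n_jA,\qquad
	0\le r_\xi(F_{j+1},F_{j+1})\le n_j\delta(\xi).
\]
By \eqref{eq:nef} and \eqref{eq:L},
\[
	L(D_j,x_i-p)\preceq(\omega_p+\Delta_{px_i})+(\omega_{q_j}+\Delta_{pq_j})
	\preceq\Xi+L(D_j,D_j).
\]
The right hand side is nef, so $L(D_j,E)\preceq m\Xi+mL(D_j,D_j)$. Since
$v_j\preceq L(F_j,F_j)+A$, the identity \eqref{eq:identity} for $L$ yields
\begin{equation}\label{eq:Ujclass}
	U_j+m\Xi+A\ \succeq\ \sum_{i<j}n_iL(D_i,D_j)
	+\Big(\frac{n_j}{2}-m\Big)L(D_j,D_j).
\end{equation}
We also have $0\le r_\xi(D_j,E)\le(m-1)\delta(\xi)$ and $C_S\le n_j$. Hence,
the identity for $r_\xi$ yields
\begin{equation}\label{eq:Ujarc}
	\Big|U_j(\xi)-\sum_{i<j}n_ir_\xi(D_i,D_j)
	-\frac{n_j}{2}r_\xi(p,q_j)\Big|\le m\,\delta(\xi).
\end{equation}

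\smallskip
\noindent\emph{Step 3: the maximum.}
Define the boundary divisor
\[
	U=\max_{1\le j\le N}10^{-j}U_j.
\]
We claim that
\begin{equation}\label{eq:Ubig}
	U\ge\tfrac13\gamma M\,\delta,
\end{equation}
and that for every arc $\xi$ with $\delta(\xi)>0$,
\begin{equation}\label{eq:winner}
	U(\xi)=10^{-j}U_j(\xi)\ \Longrightarrow\
	r_\xi(p,q_j)>0\ \text{ and }\ r_\xi(q_i,q_j)>0\ \text{ for all } i<j.
\end{equation}
Fix such an arc. Put $\rho_j=10^{-j}n_jr_\xi(p,q_j)$ and
$\rho=\max_j\rho_j$. By Lemma \ref{lem:detect} and \eqref{eq:large}, we have
$\rho\ge\gamma M\delta(\xi)\ge18m\delta(\xi)$. By \eqref{eq:r},
\[
	0\le10^{-j}\sum_{i<j}n_ir_\xi(D_i,D_j)
	\le\sum_{i<j}10^{i-j}\rho_i\le\frac{\rho}{9}.
\]
Therefore, \eqref{eq:Ujarc} gives
\[
	\frac{\rho_j}{2}-\frac{\rho}{18}\le10^{-j}U_j(\xi)
	\le\frac{\rho_j}{2}+\frac{\rho}{6}.
\]
It follows that $U(\xi)\ge4\rho/9$, which proves \eqref{eq:Ubig}. If
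$U(\xi)=10^{-j}U_j(\xi)$, it also follows that $\rho_j\ge5\rho/9>0$. For
$i<j$ we have $n_i\ge n_j$, and so
\[
	r_\xi(p,q_i)\le\frac{10^i\rho}{n_i}
	\le\frac{10^j}{n_j}\cdot\frac{\rho}{10}<r_\xi(p,q_j).
\]
The triangle inequality now gives \eqref{eq:winner}.

\smallskip
\noindent\emph{Step 4: positivity.}
We show that
\begin{equation}\label{eq:key}
	U+m\Xi+A\ \succeq\ \frac M4\,\omega_p.
\end{equation}
Let $\Gamma\subset\ol W$ be an irreducible complete curve. We first find an
index $j$ such that
\begin{equation}\label{eq:choice}
	(U-10^{-j}U_j)\cdot\Gamma\ge0,\qquad
	\Delta_{pq_j}\cdot\Gamma\ge0,\qquad
	\Delta_{q_iq_j}\cdot\Gamma=\Delta_{pq_j}\cdot\Gamma\quad(i<j).
\end{equation}

Suppose that $\Gamma$ meets $W$. Let $j$ be the least index such that $q_j$
is not identically equal to $p$ on $\Gamma\cap W$. It exists because $Q$ has
two distinct points in every fibre. The first inequality holds since
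$U-10^{-j}U_j$ is an effective boundary divisor. The second holds since the
canonical section of $\Delta_{pq_j}$ is not identically zero on $\Gamma$.
The equalities hold since $q_i=p$ on $\Gamma$ for $i<j$.

Suppose now that $\Gamma\subset\ol W\setminus W$. Choose an arc $\xi$ centred
at a general point of $\Gamma$, and choose $j$ such that this point is not in
the support of $U-10^{-j}U_j$. Then the first inequality holds, and
\eqref{eq:winner} applies. Let $a$ be one of the sections
$p,q_1,\ldots,q_{j-1}$. The locus in $\Mbar_{g,2}$ where both marked points
lie on the same irreducible component is open and contains $\Delta$. If the
image of $\Gamma$ under $(a,q_j)$ met $\Delta$, the general point of $\Gamma$
would map to this locus. This would give $r_\xi(a,q_j)=0$, contradicting
\eqref{eq:winner}. Thus $\Delta_{aq_j}\cdot\Gamma=0$ for all such $a$, and
\eqref{eq:choice} holds.

In both cases, \eqref{eq:nef}, \eqref{eq:L} and \eqref{eq:choice} give
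\begin{align*}
	L(D_i,D_j)\cdot\Gamma&=(\omega_p+\Delta_{pq_i})\cdot\Gamma\ge0
	\qquad(i<j),\\
	L(D_j,D_j)\cdot\Gamma&=(\omega_p+\omega_{q_j}+2\Delta_{pq_j})\cdot\Gamma
	\ge\omega_p\cdot\Gamma.
\end{align*}
Since $m\Xi+A$ is nef and $n_j\ge4m$, we conclude from \eqref{eq:Ujclass}
that
\[
	(U+m\Xi+A)\cdot\Gamma\ge10^{-j}(U_j+m\Xi+A)\cdot\Gamma
	\ge\frac{10^{-j}n_j}{4}\,\omega_p\cdot\Gamma
	\ge\frac M4\,\omega_p\cdot\Gamma.
\]
This proves \eqref{eq:key}.

\smallskip
\noindent\emph{Step 5: the affine cover.}
The morphism $W\to\Ccal$ given by $p$ is finite. By Lemma \ref{lem:ample},
after passing to a dominating model there is a boundary divisor
$e_W\le\delta$ such that $\omega_p-e_W$ is ample on $\ol W$. Set
$u=U-e_Y-e_W$. By \eqref{eq:key} and \eqref{eq:large},
\[
	mH_k+u\ \succeq\ \Big(\frac M4-m(s-k)-\kappa\Big)\omega_p-e_W
	\ \succeq\ \omega_p-e_W.
\]
Hence $mH_k+u$ is ample for $k=0,\ldots,s$. By \eqref{eq:Ubig} and
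\eqref{eq:large}, the boundary divisor $u-mC_1\delta$ is effective.

Let $W_k\subset W$ and $\ol W_k\subset\ol W$ be the preimages of $T_k$ and
$\ol T_k$. For sufficiently divisible $h$, the product of $\sigma_k^{hm}$
with the canonical section of $h(u-mC_1\delta)$ is a section of $h(mH_k+u)$
on $\ol W_k$. It has no zeros on $W_k\setminus W_{k+1}$. For large $h$,
Serre's vanishing theorem extends it to a section $\tilde\sigma_k$ on
$\ol W$. The open set $\{\tilde\sigma_k\ne0\}\subset\ol W$ is affine, and it
remains affine when we remove the Cartier divisor $\delta$. Thus
$W\cap\{\tilde\sigma_k\ne0\}$ is an affine open set containing
$W_k\setminus W_{k+1}$. Since $W_0=W$ and $W_{s+1}=\varnothing$, these $s+1$
sets cover $W$. \qed

\section{Finiteness of weighted Abel maps}\label{sec:abel}

It remains to prove Proposition \ref{prop:good}. The point is that the same
weights must work for all curves of genus $g$.

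\begin{proof}[Proof of Proposition \ref{prop:good} in characteristic zero]
Goodness is the quasi-finiteness of a morphism defined over $\Q$, so we may
take $\kk=\C$. We use the following theorem of Ax \cite{Ax}. \emph{Let $B$ be
an abelian variety, and let $f:(\C,0)\to(\Lie B,0)$ be a nonconstant
holomorphic germ such that $\exp f$ lies in no proper abelian subvariety.
Then the Zariski closure of the image of $(f,\exp f)$ in $\Lie B\times B$ has
dimension at least $\dim B+1$.}

Let $C$ be a curve with Jacobian $J$. For $c\in\C^g$ and $y\in C^g$, consider
the germ
\[
	\Phi_{c,y}:(C^g,y)\to\Lie J=H^0(C,K_C)^*,\qquad
	\Phi_{c,y}(z)=\sum_ic_i\int_{y_i}^{z_i}.
\]
For integral $c$, its zero set is the germ of the fibre of $\mu_c$. The point
$y$ is a nonisolated zero if and only if
\[
	\dim\Oscr_{C^g,y}\big/\big((\Phi_{c,y})+\mgot_y^k\big)\ge k
	\quad\text{for all }k.
\]
The jets of $\Phi_{c,y}$ depend algebraically on
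$(c,y)\in\C^g\times\Ccal^g$, so these conditions define a Zariski closed set.
Its projection $\Lambda\subset\C^g$ is constructible.

Let $c\in\R^g$ have algebraically independent entries over $\Q$. We claim
that $c\notin\Lambda$. Otherwise, some $\Phi_{c,y}$ vanishes along a
nonconstant germ $z(t)$ in $C^g$ with $z(0)=y$. Let $B\subset J^g$ be the
smallest abelian subvariety containing $z(t)-y$, and write
$z(t)-y=\exp f(t)$. Some $z_i$ is nonconstant, so the projection
$\mathrm{pr}_i:B\to J$ is surjective. Under the identification
$\Lie=H_1(\,\cdot\,,\R)$, all the projections are given by integer matrices.
Hence, some minor of order $2g$ of
\[
	T=\sum_ic_i\,\mathrm{pr}_i:\Lie B\to\Lie J
\]
is a nonzero integer polynomial in $c$. It follows that $T$ is surjective.
The image of $(f,\exp f)$ lies in $\ker T\times(C^g-y)$, which has dimension
$(\dim B-g)+g=\dim B$. This contradicts the theorem of Ax.

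The vectors $c$ just considered are Zariski dense, so $\Lambda$ contains no
nonempty Zariski open set. It therefore lies in a hypersurface. Consequently,
a nonzero polynomial $P$ with integer coefficients vanishes on
$\Lambda\cap\Z^g$. Choose $c^0\in\Z^g$ with $P(c^0)\ne0$, and an integer
$b>|P(c^0)|$. Every vector in $c^0+b\Z^g$ is good.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:good} in characteristic $\ell>0$]
We work over the base $\Ccal$, so that each curve $C$ has a marked point and
is embedded in its Jacobian $J$ with $0\in C$. Multiplication by $\ell^e$ on
$J$ factors through the $e$-th Frobenius morphism. Hence it is constant on
subschemes defined by the $\ell^e$-th power of a maximal ideal.

We first prove the following. \emph{If $\mathcal V$ is a closed subset of the
family of Jacobians, and all its fibres $V\subset J$ are proper subsets, then
there is an integer $a\ge1$ such that no $V$ contains a translate of $[a]C$.}

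We use induction on the maximal dimension of the fibres, starting with the
empty set. The sets $V'=\{y\in J:y+C\subset V\}$ are the fibres of a closed
subset. If $V\ne\varnothing$, then $\dim V'<\dim V$. Indeed, a component of
$V'$ of dimension $\dim V$ would be invariant under addition of $C$, and
hence equal to $J$. By induction, there is an integer $a'$ which works for
the sets $[\ell^e]^{-1}V'$, where $e$ is chosen as follows. The schemes
$\{x\in C:y+x\in V\}$ form a family of finite type, and we take $\ell^e$
larger than the lengths of all its finite members.

Put $a=1+\ell^ea'$, and suppose that $z+[a]C\subset V$. For $x_0\in C$, the
maps $x\mapsto z+ax$ and $x\mapsto z+\ell^ea'x_0+x$ agree on the subscheme of
length $\ell^e$ at $x_0$. The choice of $e$ gives $z+\ell^ea'x_0\in V'$. As
$x_0$ is arbitrary, $[\ell^e]^{-1}V'$ contains a translate of $[a']C$. This
contradiction proves the assertion.

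Suppose now that a weighted Abel map $\mu:C^i\to J$, with $0\le i<g$, is
finite for all curves. Apply the assertion to $V=\mu(C^i)$. Then
$(y,x)\mapsto\mu(y)-ax$ is finite on $C^{i+1}$ for all curves. After $g$
steps we obtain a good vector $c$.

The lengths of the fibres of $\mu_c$ are bounded by a number $h$ independent
of the curve. Let $c'\equiv c$ modulo $b=\ell^e$, where now $\ell^e>h$. Let
$I$ and $I'$ be the ideals of the fibres of $\mu_c$ and $\mu_{c'}$ through a
point $y\in C^g$. Then $\mgot_y^h\subset I$ and
$I+\mgot_y^{h+1}=I'+\mgot_y^{h+1}$. By Nakayama's lemma,
$\mgot_y^h\subset I'$. Hence $\mu_{c'}$ has finite fibres, and $c'$ is good.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arbarello} E.~Arbarello, Weierstrass points and moduli of curves,
\emph{Compositio Math.} 29 (1974), 325--342.

\bibitem{ACG} E.~Arbarello, M.~Cornalba and P.~Griffiths, \emph{Geometry of
algebraic curves, Vol.\ II}, Springer, 2011.

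\bibitem{AM} E.~Arbarello and G.~Mondello, Two remarks on the Weierstrass
flag, \emph{Contemp.\ Math.} 564 (2012), 137--144.

\bibitem{Ax} J.~Ax, Some topics in differential algebraic geometry I:
Analytic subgroups of algebraic groups, \emph{Amer.\ J.\ Math.} 94 (1972),
1195--1204.

\bibitem{BE} L.~Bers and L.~Ehrenpreis, Holomorphic convexity of
Teichm\"uller spaces, \emph{Bull.\ Amer.\ Math.\ Soc.} 70 (1964), 761--764.

\bibitem{Birkar} C.~Birkar, The augmented base locus of real divisors over
arbitrary fields, \emph{Math.\ Ann.} 368 (2017), 905--921.

\bibitem{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron
models}, Springer, 1990.

\bibitem{BBP} T.~Brendle, N.~Broaddus and A.~Putman, The high-dimensional
cohomology of the moduli space of curves with level structures II: punctures
and boundary, arXiv:2003.10913.

\bibitem{Diaz} S.~Diaz, A bound on the dimensions of complete subvarieties of
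$\mathcal M_g$, \emph{Duke Math.\ J.} 51 (1984), 405--408.

\bibitem{FL} C.~Fontanari and E.~Looijenga, A perfect stratification of
$\mathcal M_g$ for $g\le5$, arXiv:0708.3424.

\bibitem{FPa} C.~Fontanari and S.~Pascolutti, An affine open covering of
$\mathcal M_g$ for $g\le5$, \emph{Geom.\ Dedicata} 158 (2012), 61--68.

\bibitem{Forstneric} F.~Forstneri\v c, The universal family of punctured
Riemann surfaces is Stein, arXiv preprint, 2025.

\bibitem{FPu} N.~Fullarton and A.~Putman, The high-dimensional cohomology of
the moduli space of curves with level structures, \emph{J.\ Eur.\ Math.\
Soc.} 22 (2020), 1261--1287.

\bibitem{GK} S.~Grushevsky and I.~Krichever, The universal Whitham hierarchy
and geometry of the moduli space of pointed Riemann surfaces,
arXiv:0810.2139.

\bibitem{HL} R.~Hain and E.~Looijenga, Mapping class groups and moduli spaces
of curves, \emph{Proc.\ Sympos.\ Pure Math.} 62, Part 2 (1997), 97--142.

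\bibitem{Harer} J.~Harer, The virtual cohomological dimension of the mapping
class group of an orientable surface, \emph{Invent.\ Math.} 84 (1986),
157--176.

\bibitem{Hartshorne} R.~Hartshorne, Cohomological dimension of algebraic
varieties, \emph{Ann.\ of Math.} 88 (1968), 403--450.

\bibitem{deJong} A.~J.~de Jong, Smoothness, semi-stability and alterations,
\emph{Publ.\ Math.\ IH\'ES} 83 (1996), 51--93.

\bibitem{Keel} S.~Keel, Basepoint freeness for nef and big line bundles in
positive characteristic, \emph{Ann.\ of Math.} 149 (1999), 253--286.

\bibitem{Looijenga1995} E.~Looijenga, On the tautological ring of
$\mathcal M_g$, \emph{Invent.\ Math.} 121 (1995), 411--419.

\bibitem{Looijenga2012} E.~Looijenga, Cohomological amplitude for
constructible sheaves on moduli spaces of curves, arXiv:1203.4548.

\bibitem{Mondello} G.~Mondello, On the cohomological dimension of the moduli
space of Riemann surfaces, \emph{Duke Math.\ J.} 166 (2017), 1463--1515.

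\bibitem{MB} L.~Moret-Bailly, M\'etriques permises, \emph{Ast\'erisque} 127
(1985), 29--87.

\bibitem{Mumford} D.~Mumford, A remark on Mordell's conjecture,
\emph{Amer.\ J.\ Math.} 87 (1965), 1007--1016.

\bibitem{RV} M.~Roth and R.~Vakil, The affine stratification number and the
moduli space of curves, arXiv:math/0406384.

\bibitem{Silverman} J.~H.~Silverman, Heights and the specialization map for
families of abelian varieties, \emph{J.\ Reine Angew.\ Math.} 342 (1983),
197--211.

\bibitem{Stein} K.~Stein, \"Uberlagerungen holomorph-vollst\"andiger
komplexer R\"aume, \emph{Arch.\ Math.} 7 (1956), 354--361.

\bibitem{YZ} X.~Yuan and S.-W.~Zhang, Adelic line bundles on quasi-projective
varieties, arXiv:2105.13587.

\bibitem{Zhang} S.-W.~Zhang, Admissible pairing on a curve,
\emph{Invent.\ Math.} 112 (1993), 171--193.

\end{thebibliography}

\end{document}
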